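# Lattice points in almost every ellipsoid: beyond the exponent $d/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the points of a lattice in the dilates $R\Omega$ of a fixed smooth convex body of positive curvature in $\mathbb R^d$. For the ball and almost every lattice, the error is conjectured to be $O(R^{(d-1)/2+\varepsilon})$. For $d\ge4$ the best known exponent has been $d/2$, due to Jarník and Schmidt. We treat a random deformation of the lattice as a phase screen on the boundary, and split the count into a specular part, the volume, and a speckle part. Showing that the speckle adds up incoherently, we obtain for almost every lattice the exponent $\frac{d-1}{2}+\frac{d-1}{2(d^2+d-1)}$. It equals $3/5$ in the plane and $12/11$ in space. The conjectured exponent itself is obtained for the mean of order $2d+2$ over the radius. The pointwise conjecture remains open, by less than $1/(2d+4)$ in the exponent.

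## Introduction

Counting lattice points in a large convex body is a problem shared by number theory, geometry and spectral theory. For the ball, it amounts to counting the values of a positive quadratic form, or the eigenvalues of a flat torus. The volume gives the main term, and the error depends on the arithmetic of the lattice. For the ball and $\mathbb Z^d$ with $d\ge5$, the error has order $R^{d-2}$. For no lattice is it $o(R^{(d-1)/2})$ [Hl]. Götze [Gö] conjectured that $(d-1)/2$ is the true exponent for almost every ellipsoid. We refer to [IKKN] for a survey.

Jarník [Ja] proved the bound $O(R^{d/2+\varepsilon})$ for almost every diagonal ellipsoid, and Schmidt [S1] proved it for almost every lattice. This is the square root of the volume, and to our knowledge it has not been improved in any dimension $d\ge4$. In dimensions two and three, better exponents hold for all smooth bodies of positive curvature: $131/208$ by Huxley [Hu] and $231/158$ by Guo [Gu]. Li and Yang [LY] reach $0.6289\ldots$ for the circle, and describe $5/8$ as the apparent limit of existing methods. The recent papers [CGZZ, BK] also concern the standard lattice. For random lattices the conjectured exponent is known in mean square [PT, HIW, Ke], and upper bounds for thin shells are given in [GM].

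Our approach has an analogy with the work of Gomez and Sølna [GS] on waves scattered by a rough interface. There, height fluctuations of the size of a wavelength act as a random phase screen. The scattered field consists of a deterministic specular component and a speckle, to which distinct patches of the interface contribute incoherently. Poisson summation puts the lattice point problem in the same form: the error is the far field of $\partial(R\Omega)$, sampled on the dual lattice. We therefore ask (*i*) how high a moment of this field obeys the law of incoherent summation, and (*ii*) what follows for one lattice and all radii. We take this terminology from [GS], but none of its theorems.

There are three obstacles.

First, the interface in [GS] is mixing, whereas a lattice has finitely many parameters. On each patch, however, these parameters produce an arbitrary *quadratic* screen. This lets us apply the decoupling theorem of Guo, Oh, Zhang and Zorin-Kranich [GOZZ], which builds on [BD, GZ]. We iterate it in the manner of [PS] and of the variable coefficient theory of [BHS].

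Second, the dual lattice clusters near rational subspaces. The number of its points in a thin sector has controlled moments only up to order $d$. We therefore measure the field in $L^{2d+2}$ but sum the sectors in $\ell^d$, and check that decoupling loses nothing for this pair.

Third, at short wavelengths a sector holds too many dual points. We then apply the same inequality to the original lattice.

Section 1 states the results and Section 2 sets up the model. Section 3 separates the specular and speckle components, and Section 4 states the incoherent summation estimate. Sections 5 and 6 treat long and short wavelengths. Sections 7 and 8 and three appendices contain the remaining proofs.

## 1. Summary of results

Let $d\ge2$. Let $\Omega\subset\mathbb R^d$ be a compact convex set with the origin in its interior, whose boundary is $C^\infty$ and has positive Gaussian curvature. For $g\in GL_d(\mathbb R)$ put
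$$
P_g(R)=\#(g\mathbb Z^d\cap R\Omega)-\frac{|\Omega|R^d}{|\det g|},
\qquad
\beta_d=\frac{d-1}{2(d^2+d-1)} .
$$

**Theorem 1.1.** *For Lebesgue almost every $g$ and every $\varepsilon>0$, there is a constant $C$ such that, for all $R,T\ge1$,*
$$
|P_g(R)|\le C R^{\frac{d-1}2+\beta_d+\varepsilon}, \tag{1.1}
$$
$$
\Big(\frac1T\int_T^{2T}|P_g(R)|^{2d+2}\,dR\Big)^{\frac1{2d+2}}\le C\,T^{\frac{d-1}2+\varepsilon}. \tag{1.2}
$$

Both properties are invariant under scaling of $g$, so they hold for almost every unimodular lattice. Taking the ball and $Q(x)=|gx|^2$ gives the following.

**Corollary 1.2.** *For almost every positive definite quadratic form $Q$ in $d$ variables,*
$$
\#\{x\in\mathbb Z^d:Q(x)\le R^2\}=\operatorname{vol}\{Q\le1\}\,R^d+O_{Q,\varepsilon}\big(R^{\frac{d-1}2+\beta_d+\varepsilon}\big).
$$
*The same remainder holds in Weyl's law for the eigenvalues up to $R^2$ of almost every flat torus.*

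| $d$ | earlier exponent | Theorem 1.1 | conjecture |
|---|---|---|---|
| 2 | $131/208\approx0.630$ | $3/5$ | $1/2$ |
| 3 | $231/158\approx1.462$ | $12/11\approx1.091$ | $1$ |
| 4 | $2$ | $30/19\approx1.579$ | $3/2$ |
| 5 | $5/2$ | $60/29\approx2.069$ | $2$ |
| 10 | $5$ | $495/109\approx4.541$ | $9/2$ |

Thus the exponent of a typical ellipsoid is strictly below $d/2$ in every dimension, and its distance from $(d-1)/2$ tends to zero as $d$ grows. We do not prove (1.1) with $\beta_d$ replaced by $0$. The end of Section 8 identifies the frequencies responsible for this gap.

## 2. The model

**The body.** Write $m=d-1$ and $e(x)=e^{2\pi ix}$. A function on $\mathbb R^d\setminus\{0\}$ is *admissible* if it is positive, smooth and homogeneous of degree one, with a nonnegative Hessian of rank $m$. The gauge and the support function of $\Omega$,
$$
\rho(x)=\min\{R\ge0:x\in R\Omega\},\qquad h(\xi)=\max_{x\in\Omega}x\cdot\xi,
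$$
are admissible. Stationary phase ([Hl], [Hö, §7.7]) gives, for $|\xi|\ge1$,
$$
\widehat{\mathbf 1}_\Omega(\xi)=b(-\xi)\,e(h(-\xi))+\overline{b(\xi)}\,e(-h(\xi)),
\qquad
|\partial^\gamma b(\xi)|\le C_\gamma|\xi|^{-\frac{d+1}2-|\gamma|}. \tag{2.1}
$$

**The scales.** Throughout, $T$ is large and $R\in I_T=[3T/4,5T/2]$. The frequency dual to the radius has size $K$, so the wavelength is $1/K$.

For dyadic $\delta\le1$, partition each face of $[-1,1]^d$ into cubes of side $\delta$. The cones over these cubes, made disjoint, are the *sectors of width $\delta$*. There are about $\delta^{-m}$ of them. Over one sector, $\partial(R\Omega)$ deviates from its tangent plane by about $T\delta^2$. This height equals a wavelength at the critical width $\delta=(TK)^{-1/2}$.

We write $X\lessapprox Y$ if $X\le C_\varepsilon T^\varepsilon Y$ for every $\varepsilon>0$. A quantity is *negligible* if it is $O(T^{-A})$ for every $A$. Implied constants may depend on $\Omega$, on fixed compact sets and cutoffs, and on the auxiliary exponents $\varepsilon,\eta,A$.

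**Random deformations.** The matrix $g$ ranges over a compact set $U\subset GL_d(\mathbb R)$, equipped with Lebesgue measure. We need two properties of this family. The first says that it produces every quadratic screen.

**Lemma 2.1.** *Let $\phi$ be admissible and $t_0\in\mathbb R^m$. The map sending $g\in GL_d(\mathbb R)$ to the Taylor polynomial of degree two of $t\mapsto\phi(g(t,1))$ at $t_0$ is a submersion.*

The second is a local version of the mean value estimates of Siegel and Rogers [Ro], including the endpoint moment.

**Lemma 2.2.** *If $E\subset\{|y|\le L\}$ is a Borel set and $L\ge2$, then*
$$
\int_U\#(g\mathbb Z^d\cap E)^d\,dg\lesssim(1+|E|)^d\log L .
$$

These lemmas are proved in Appendices A and B.

## 3. Specular and speckle components

Fix a real $\chi\in C_c^\infty((1/4,4))$ equal to $1$ on $[1/2,3]$, and set $p_g(r)=\chi(r/T)P_g(r)$. The *speckle at frequency $K$* is
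$$
S_K(g,R)=T^{-m/2}\int w(t/K)\,\widehat{p_g}(t)\,e(tR)\,dt . \tag{3.1}
$$
The profile $w$ is smooth and supported in $[1/2,2]$. All estimates are uniform when $w$ ranges over a bounded subset of $C^\infty$.

**Lemma 3.1.** *There is $c>0$ such that $\widehat{p_g}(t)$ is negligible for $|t|\le2c$ and $g\in U$. For $c\le K\le T^d$, $g\in U$ and $R\in I_T$, we have, up to negligible errors,*
$$
S_K(g,R)=K^{-\frac{d+1}2}\sum_{k\in\mathbb Z^d,\ |k|\asymp K}a_k(g,R)\,e\big(Rh(g^{-\top}k)\big), \tag{3.2}
$$
$$
S_K(g,R)=T^{-\frac m2}\sum_{x\in\mathbb Z^d,\ |x|\asymp T}\int w(t/K)\,e\big(t(R-\rho(gx))\big)\frac{dt}{2\pi it}. \tag{3.3}
$$
*The ranges of summation do not depend on $g$. The amplitudes $a_k$ and each of their $g$-derivatives are uniformly bounded near $U$.*

The proof is in Appendix C. The first assertion says that the specular part of the count is just the volume. The two formulas describe the speckle through the dual lattice and through the lattice itself. From (3.2) we get the bound for fully coherent summation,
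$$
|S_K(g,R)|\lesssim K^{m/2}. \tag{3.4}
$$
Incoherent summation would give $K^{-1/2}$.

## 4. Incoherent summation over sectors

Let $\phi$ be admissible, and let $\mu$ be a complex measure of total variation $\|\mu\|$. For a sector $\tau$ put
$$
u(g)=\int e(\phi(gy))\,d\mu(y),\qquad u_\tau(g)=\int_\tau e(\phi(gy))\,d\mu(y).
$$

**Proposition 4.1.** *Let $U'\subset GL_d(\mathbb R)$ be a compact neighbourhood of $U$. Let $d\le q\le2d+2$, $0<\eta<1$ and $\Lambda\ge2$. Suppose that $\mu$ is supported in the layer*
$$
\Lambda\le|y|_\infty\le\Lambda+\Lambda^{1-\eta}.
$$
*Then, for every $A$ and every dyadic $\delta$ with $\Lambda^{-1/2}\lesssim\delta\le1$,*
$$
\|u\|_{L^q(U)}\lesssim\Lambda^{C\eta}\,\delta^{-m/2}\Big(\delta^m\sum_\tau\|u_\tau\|_{L^q(U')}^d\Big)^{1/d}+\Lambda^{-A}\|\mu\|. \tag{4.1}
$$
*The sum runs over the sectors of width $\delta$, and $C$ depends only on $d$.*

Down to the critical width, the field is thus essentially bounded by the square root of the number of sectors times their mean amplitude. The proof is given in Section 7.

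## 5. The case of long wavelengths: sectors of the dual lattice

A sector of critical width contains on average $K^d(TK)^{-m/2}$ of the points in (3.2). Put
$$
\nu=\max\big(1,\,K^{\frac{d+1}2}T^{-\frac m2}\big).
$$
Then $\nu=1$ exactly when $K\le T^{m/(d+1)}$.

**Proposition 5.1.** *For $q=2d+2$, $c\le K\le T^d$ and $R\in I_T$,*
$$
\|S_K(\cdot,R)\|_{L^q(U)}\lessapprox K^{-1/2}\,\nu^{\frac12-\frac1q}.
$$

*Proof.* Multiply the amplitudes in (3.2) by a cutoff equal to $1$ on $U$, and expand them in Fourier series in $g$. The coefficients decay rapidly, uniformly in $k$. After the change of vari$g\mapsto g^{-\top}$, it suffices to prove, on any compact set $U$, that
$$
\|u\|_{L^q(U)}\lessapprox K^{d/2}\nu^{\frac12-\frac1q},
\qquad
u(g)=\sum_{|k|\asymp K}c_k\,e(Rh(gk)),\quad|c_k|\le1. \tag{5.1}
$$
Split the points $y=Rk$ into $O((TK)^\eta)$ layers as in Proposition 4.1, each with $\Lambda\asymp TK$. Since $\eta$ is arbitrary, we may consider one layer. Choose a dyadic $\delta\le1$ with $K^d\delta^m\asymp\nu$. Then $\delta\gtrsim\Lambda^{-1/2}$. Let $n_\tau$ be the number of points $k$ of the sum that lie in $\tau$.

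**One sector.** Let $k\ne k'$ lie in $\tau$. Every $g$-derivative of $h(gk)-h(gk')$ is $O(|k-k'|)$, because smooth functions homogeneous of degree one are Lipschitz. The gradient is the matrix
$$
G=z\,k^\top-z'k'^\top,\qquad z=\nabla h(gk),\quad z'=\nabla h(gk'),\quad |z|\asymp1 .
$$
We claim that $|G|\gtrsim|k-k'|$. This is clear unless $|G|$ is a small multiple of $K$. In that case, multiplying on the left by $z^\top/|z|^2$ gives
$$
|k-\lambda k'|\lesssim|G|,\qquad \lambda=z\cdot z'/|z|^2 .
$$
As $k$ and $k'$ lie over the same face of the cube, $\lambda$ is positive and of order one. Since $\nabla h$ is homogeneous of degree zero, $|z-z'|\lesssim|G|/K$. Hence $|\lambda-1|\lesssim|G|/K$, and the claim follows.

Integrate $|u_\tau|^2$ against a smooth compactly supported majorant of $\mathbf 1_{U'}$. By integration by parts, each off-diagonal term is $O((T|k-k'|)^{-A})$. Thus $\|u_\tau\|_{L^2(U')}^2\lesssim n_\tau$. Together with $|u_\tau|\le n_\tau$, this gives
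$$
\|u_\tau\|_{L^q(U')}\lesssim n_\tau^{1-1/q}. \tag{5.2}
$$

**The average over sectors.** Let $U_0=\{g:\|g\|,\|g^{-1}\|\le2\}$. Let $E$ be the cylinder centred at $0$ with axis $\mathbf e_d$, length $CK$ and radius $CK\delta$, where $C$ is large. Then $|E|\asymp\nu$.

If $g\in U_0$ and $g^{-1}\mathbf e_d\in\tau$, then $g$ maps all the $n_\tau$ points into $E$. The sets of such $g$ are disjoint as $\tau$ varies. By rotation invariance, each has measure of order $\delta^m$. Lemma 2.2 yields
$$
\delta^m\sum_\tau n_\tau^d\lesssim\int_{U_0}\#(g\mathbb Z^d\cap E)^d\,dg\lessapprox\nu^d. \tag{5.3}
$$

By (4.1), (5.2), (5.3) and Hölder's inequality, $\|u\|_{L^q(U)}\lessapprox\delta^{-m/2}\nu^{1-1/q}$. This is (5.1). $\square$

## 6. The case of short wavelengths: patches of the boundary

When $\nu$ is large, most critical patches of the boundary have no lattice point within a wavelength. We then stop at larger patches, each with about one such point.

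**Proposition 6.1.** *For $T^{m/(d+1)}\le K\le T^m$ and $R\in I_T$,*
$$
\|S_K(\cdot,R)\|_{L^d(U)}\lessapprox K^{-1/2}.
$$

*Proof.* The complex conjugate of the sum in (3.3) has the form $\int e(\rho(gy))\,d\mu(y)$. The measure $\mu$ is carried by the points $y=tx$, for which $|y|\asymp TK$, and $\|\mu\|\lesssim T^d$.

Insert a smooth partition of unity in $|y|_\infty$, with $O((TK)^\eta)$ pieces, each supported in a layer. Let $u$ be the function given by one piece. Choose a dyadic $\delta\le1$ with $\delta^m\asymp K/T^m$. The lower bound on $K$ gives $\delta\gtrsim(TK)^{-1/2}$.

The $j$th derivative of the new cutoff with respect to $t$ is $O((TK)^{\eta j}K^{-j})$. Each $t$-integral is therefore bounded, and is negligible unless
$$
|\rho(gx)-R|\le W:=(TK)^{2\eta}/K .
$$
For a sector $\tau$ of width $\delta$, let $E_\tau=\{y\in\tau:|\rho(y)-R|\le W\}$. For small $\eta$,
$$
|E_\tau|\lesssim T^m\delta^mW\lesssim(TK)^{2\eta}.
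$$
If $g\in U'$, each cone $g\tau$ meets boundedly many sectors, and each sector meets boundedly many such cones. Hence
$$
\sum_\tau|u_\tau(g)|^d\lesssim1+\sum_\tau\#(g\mathbb Z^d\cap E_\tau)^d .
$$
Integrating and using Lemma 2.2, we find
$$
\delta^m\sum_\tau\|u_\tau\|_{L^d(U')}^d\lesssim(TK)^{2d\eta}\log T .
$$
Apply (4.1) with $q=d$ and sum over the pieces. Since $\eta$ is arbitrary,
$$
\|S_K(\cdot,R)\|_{L^d(U)}\lessapprox T^{-m/2}\delta^{-m/2}\asymp K^{-1/2}.\qquad\square
$$

## 7. Proof of Proposition 4.1

### 7.1 Exactly quadratic screens

We first recall [GOZZ, Theorem 1.1]. Let $\mathbf Q$ be an $n$-tuple of real quadratic forms on $\mathbb R^m$, and let $2\le r\le q<\infty$. Let $\mathfrak d_{j,n'}$ be the least number of variables on which $B'\cdot(\mathbf Q\circ B)$ can depend, where $B$ is an $m\times m$ matrix of rank $j$ and $B'$ is an $n'\times n$ matrix of rank $n'$. Set
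$$
\Gamma=\max_{0\le j\le m}\ \max_{0\le n'\le n}\Big[j\Big(1-\frac1q-\frac1r\Big)-\mathfrak d_{j,n'}\Big(\frac12-\frac1q\Big)-\frac{2(n-n')}q\Big].
$$
Partition $[0,1]^m$ into cubes $\square$ of dyadic side $1/M$. Suppose that $\widehat{f_\square}$ is supported within $O(M^{-2})$ of the graph of $\mathbf Q$ over $\square$. Then, for every $\eta>0$,
$$
\Big\|\sum_\square f_\square\Big\|_q\lesssim M^{\Gamma+\eta}\Big(\sum_\square\|f_\square\|_q^r\Big)^{1/r}. \tag{7.1}
$$

We take $r=d$, $\mathbf Q(s)=(s_is_j)_{i\le j}$ and $n=m(m+1)/2$. We claim that
$$
\Gamma\le m\Big(\frac12-\frac1d\Big)\qquad\text{for }d\le q\le2d+2. \tag{7.2}
$$

Write $l=\mathfrak d_{j,n'}$, so that $0\le l\le j$. On the space of all quadratic forms, composition with $B$ has a kernel of dimension $n-j(j+1)/2$. The forms in $l$ variables have dimension $l(l+1)/2$. Therefore
$$
2(n-n')\ge j(j+1)-l(l+1).
$$
Substituting this in the bracket gives an upper bound that is convex in $l$, so it suffices to consider $l=j$ and $l=0$. At $l=j$ the bound is $j(1/2-1/d)$. At $l=0$ it is at most
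$$
F(j)=j\Big(1-\frac1d\Big)-\frac{j(j+2)}{2d+2}.
$$
We have $F(m)=m(1/2-1/d)$. For $1\le j\le m$,
$$
F(j)-F(j-1)=1-\frac1d-\frac{2j+1}{2d+2}\ge\frac3{2d+2}-\frac1d\ge0 .
$$
This proves (7.2).

Inequality (7.1) remains true for functions of further variables whose dual frequencies are unrestricted. Indeed, we apply it to each slice and use Minkowski's inequality, as $d\le q$.

### 7.2 One change of scale

Let $M$ be the largest power of two with $M^2\le\Lambda^\eta$. We may assume that $M$ is large, since otherwise $\Lambda$ and the number of sectors are bounded. Let $\tau$ be a sector of width $\sigma$, where
$$
\sigma\le M^{-2},\qquad L:=\Lambda\sigma^2\ge M^3. \tag{7.3}
$$
Let $U_2\subset GL_d(\mathbb R)$ be a compact neighbourhood of a compact set $U_1$. We prove that
$$
\|u_\tau\|_{L^q(U_1)}\lesssim M^{m(\frac12-\frac1d)+\eta}\Big(\sum_{\tau'\subset\tau}\|u_{\tau'}\|_{L^q(U_2)}^d\Big)^{1/d}+\Lambda^{-A}\|\mu\|, \tag{7.4}
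$$
where the sectors $\tau'$ have width $\sigma/M$.

**Coordinates.** After a signed permutation of the axes, the points of $\tau\cap\operatorname{supp}\mu$ have the form
$$
y=\Lambda\alpha\,(t_0+\sigma s,1),\qquad s\in[0,1]^m,\quad1\le\alpha\le1+M^{-2}.
$$
Let $z=(z_0,z_1,z_2)$ be the Taylor coefficients of degrees $0,1,2$ in Lemma 2.1. By that lemma, $z$ can be completed to a coordinate system $(z,\omega)$ on a ball around any point of $U_1$. By compactness, the radius of the ball and the derivative bounds for the chart and its inverse are uniform in the centre and in $t_0\in[-1,1]^m$.

It therefore suffices to estimate $\psi u_\tau$, where $0\le\psi\le1$ is a cutoff with bounded derivatives, supported in one such ball and in $U_2$.

Fix $\omega$. Set $X=\Lambda(z_0,\sigma z_1,\sigma^2z_2)$ and $\gamma(s)=(1,s,\mathbf Q(s))$. Taylor's formula reads
$$
\phi(gy)=\alpha\,X\cdot\gamma(s)+\Lambda\alpha\sigma^3\varrho(z,\omega,s),
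$$
where every $z$-derivative of $\varrho$ is bounded. The $X$-derivatives of order $j$ of the last term are $O(\sigma L^{1-j})$, and those of $\psi$ are $O(L^{-j})$. In particular,
$$
\nabla_X\,\phi(gy)=\gamma(s)+O(M^{-2}).
$$

**Frequency localization.** Suppose that $|\zeta-\gamma(s)|\ge C_1M^{-2}$, with $C_1$ large. The phase $\phi(gy)-\zeta\cdot X$ then has gradient at least $|\zeta-\gamma(s)|/2$. The support of $\psi$ has $X$-volume $O(\Lambda^{d^2})$. Integrating by parts $N$ times gives
$$
\Big|\int\psi\,e\big(\phi(gy)-\zeta\cdot X\big)\,dX\Big|
\lesssim_N\Lambda^{d^2}\big(L|\zeta-\gamma(s)|\big)^{-N}
\le\Lambda^{d^2}M^{-N}\big(M^2|\zeta-\gamma(s)|\big)^{-N}. \tag{7.5}
$$

Each $\tau'$ corresponds to a cube $\square$ of side $1/M$ in the variable $s$. Define $f_\square$ by restricting the Fourier transform of $\psi u_{\tau'}$ in $X$ to the $C_1M^{-2}$-neighbourhood of $\gamma(\square)$. Since $M\asymp\Lambda^{\eta/2}$, the bound (7.5) and the Hausdorff–Young inequality give
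$$
\|\psi u_{\tau'}-f_\square\|_{L^q(dX)}\lesssim\Lambda^{-A}\|\mu\|
$$
for every $A$.

Apply (7.1) and (7.2) to the $f_\square$, with $\omega$ and the first coordinate of $X$ as the further variables. The Jacobian of $z\mapsto X$ appears on both sides, and that of the chart is of order one. This proves (7.4).

### 7.3 Iteration

If $\delta\ge M^{-4}$, then (4.1) follows from the triangle and Hölder inequalities.

Otherwise, first split $u$ into sectors of width $M^{-2}$, at a cost $O(M^{2m})$. Apply (7.4) repeatedly, as long as the current width satisfies $\sigma>M^2\delta$. Condition (7.3) holds at each step because $\Lambda\sigma^2\gtrsim M^4$. There are $O(1/\eta)$ steps, and we use a fixed nested sequence of compact sets between $U$ and $U'$. The product of the constants is
$$
O_\eta\big(\delta^{-m(\frac12-\frac1d)-\eta}\big).
$$
The process ends at a width between $M\delta$ and $M^2\delta$. The triangle inequality takes us to width $\delta$ at a further cost $O(M^{2m})$. The error terms are multiplied only by fixed powers of $\Lambda$, and $A$ is arbitrary. This proves (4.1). $\square$

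## 8. Proof of Theorem 1.1

**Smoothing.** Fix an even Schwartz function $\varphi\ge0$ of integral one, with $\widehat\varphi$ supported in $[-1,1]$. For $T^{2/5}\le H\le T^{m/2}$, put $\varphi_H=H\varphi(H\,\cdot)$ and $\ell=T^\varepsilon/H$, where $0<\varepsilon<2/5$.

The counting function is nondecreasing. For $R\in[T,2T]$ and $0\le v\le2\ell$ we therefore have
$$
P_g(R-v)-CT^m\ell\le P_g(R)\le P_g(R+v)+CT^m\ell .
$$
The mass of $\varphi_H$ outside $[-\ell,\ell]$ is negligible, so averaging gives
$$
|P_g(R)|\le\max_\pm|p_g*\varphi_H(R\pm\ell)|+O(T^m\ell).
$$
Take a smooth dyadic partition of unity $\sum_Kw_0(t/K)=1$ on $t>0$, with $w_0$ supported in $[1/2,2]$. Use the profiles $w(s)=w_0(s)\widehat\varphi(sK/H)$ in (3.1). Since $p_g$ is real, Lemma 3.1 yields
$$
T^{-m/2}|P_g(R)|\lesssim\sum_\pm\ \sum_{\substack{c\le K\le2H\\K\text{ dyadic}}}|S_K(g,R\pm\ell)|+\frac{T^{m/2+\varepsilon}}H . \tag{8.1}
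$$
The sum has $O(\log T)$ terms.

**The supremum over the radius.** Put $S_K^*(g)=\sup_{R\in I_T}|S_K(g,R)|$. For $F\in C^1(I_T)$,
$$
\sup_{I_T}|F|^q\le\frac1{|I_T|}\int_{I_T}|F|^q+q\int_{I_T}|F|^{q-1}|F'| .
$$
The function $K^{-1}\partial_RS_K$ is again of the form (3.1). Hence Propositions 5.1 and 6.1 give, in their respective ranges,
$$
\|S_K^*\|_{L^{2d+2}(U)}\lessapprox(TK)^{\frac1{2d+2}}K^{-\frac12}\,\nu^{\frac d{2d+2}}, \tag{8.2}
$$
$$
\|S_K^*\|_{L^d(U)}\lessapprox(TK)^{\frac1d}K^{-\frac12}. \tag{8.3}
$$

**Proof of (1.1).** Write $D=d^2+d-1$, so that
$$
\beta_d=\frac m{2D}=\frac{1-d/D}{2d+2}.
$$
Take $H=T^{m/2-\beta_d}$. We show that $\|S_K^*\|_{L^1(U)}\lessapprox T^{\beta_d}$ for every term of (8.1). Write $K=T^\kappa$. Constant factors in $K$ at the ends of the ranges below do not affect the bounds.

1. If $\kappa\le1/D$, then (3.4) gives the exponent $m\kappa/2\le\beta_d$.

2. If $1/D\le\kappa\le m/(d+1)$, then $\nu=1$, and (8.2) gives the exponent
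$$
\frac{1-d\kappa}{2d+2}\le\beta_d .
$$

3. If $m/(d+1)\le\kappa\le1-2/(mD)$, then $\nu=T^{((d+1)\kappa-m)/2}$, and (8.2) gives the exponent
$$
\frac1{2d+2}\Big(1-\frac{dm}2(1-\kappa)\Big)\le\beta_d .
$$

4. If $d\ge4$ and $\kappa\ge1-2/(mD)$, then (8.3) gives an exponent at most
$$
\frac{1-\kappa}4\le\frac1{2mD}\le\beta_d .
$$

The first three cases suffice when $d\le3$. For $d=2$ we have $H=T^{2/5}$, and the third case reaches $T^{3/5}$. For $d=3$ we have $H=T^{10/11}$, which is the end of the third case.

It follows from (8.1) that
$$
\int_U\sup_{T\le R\le2T}|P_g(R)|\,dg\lessapprox T^{m/2+\beta_d}.
$$
For each $\varepsilon>0$, the series
$$
\sum_{T=1,2,4,\dots}T^{-m/2-\beta_d-\varepsilon}\sup_{T\le R\le2T}|P_g(R)|
$$
is thus integrable on $U$, and so is finite almost everywhere. Taking countably many $\varepsilon$ and $U$ proves (1.1).

**Proof of (1.2).** Take $H=T^{m/2}$ and $q=2d+2$ in (8.1). If $K\le2T$, then $\nu\lesssim K$, and Proposition 5.1 gives
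$$
\int_U\frac1T\int_{I_T}|S_K(g,R)|^q\,dR\,dg\lessapprox1 .
$$
Terms with $K>2T$ occur only when $d\ge4$, and for them (8.3) gives $\|S_K^*\|_{L^1(U)}\lessapprox1$. Therefore
$$
\int_U\Big(\frac1T\int_T^{2T}|P_g(R)|^q\,dR\Big)^{1/q}dg\lessapprox T^{m/2}.
$$
The same summation proves (1.2) for dyadic $T$, and hence for all $T$. $\square$

**The remaining frequencies.** Let $d\ge5$. The right side of (8.3) is at most $1$ throughout its range, and that of (8.2) is at most $1$ for $T^{1/d}\le K\le T^{m/(d+1)}$. So for almost every lattice, all frequencies $K\ge T^{1/d}$ already satisfy the conjectured bound, uniformly in the radius. What remains of the conjecture concerns only the $O(T)$ dual vectors of length $O(T^{1/d})$.

## Appendix A. Proof of Lemma 2.1

Put $\Phi(y)=\phi(gy)$, $y_0=(t_0,1)$ and $W_v(t)=v\cdot\nabla\Phi(t,1)$ for $v\in\mathbb R^d$. Differentiate $\phi(g(t,1))$ along the curves $g(I+sB)$, with $B$ of rank one. This produces every function $a(t)W_v(t)$ with $a$ affine.

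By homogeneity, $W_{y_0}(t_0)=\Phi(y_0)>0$ and $\nabla W_{y_0}(t_0)=0$. The kernel of $\nabla^2\Phi(y_0)$ is $\mathbb Ry_0$, so this Hessian is positive definite on $\{y_d=0\}$. The gradients of $W_{\mathbf e_1},\dots,W_{\mathbf e_m}$ at $t_0$ are therefore a basis of $\mathbb R^m$. Hence the functions $W_v$ realize every Taylor polynomial of degree one.

Choose $v$ with $W_v(t)=(t-t_0)_j+O(|t-t_0|^2)$, and take $a(t)=(t-t_0)_i$. The product has second order Taylor polynomial $(t-t_0)_i(t-t_0)_j$. Together with the variations for $a=1$, these span all polynomials of degree at most two. $\square$

## Appendix B. Proof of Lemma 2.2

We first show that, for $1\le j\le d$ and every Borel function $F\ge0$ on $\mathbb R^{d\times j}$,
$$
\int_U\sum_{\substack{Z\in\mathbb Z^{d\times j}\\\operatorname{rank}Z=j}}F(gZ)\,dg\lesssim\int F(Y)\,dY. \tag{B.1}
$$
Write $\Delta(Z)=\det(Z^\top Z)^{1/2}$. The map $g\mapsto gZ$ acts on each row by a linear surjection of Jacobian $\Delta(Z)$. The image of $\mathbf 1_U\,dg$ therefore has density at most $C\Delta(Z)^{-d}\mathbf 1_{UZ}(Y)$.

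Fix $Y$, and suppose that $Y\in UZ$ for some $Z$ in the sum. Every such $Z$ satisfies $\Delta(Z)\asymp\Delta(Y)$, and its rows lie in the ellipsoid
$$
\mathcal E=\{v^\top Y:|v|\le C\}\subset\mathbb R^j,\qquad|\mathcal E|\asymp\Delta(Y).
$$
Thus $\mathcal E$ contains $j$ independent integer vectors. The parallelepiped they span contains a fundamental domain for $\mathbb Z^j$. Its translates by the points of $\mathcal E\cap\mathbb Z^j$ are disjoint subsets of $(j+1)\mathcal E$. Hence $\#(\mathcal E\cap\mathbb Z^j)\lesssim\Delta(Y)$, and there are $O(\Delta(Y)^d)$ such matrices $Z$. The sum of the densities is bounded, which proves (B.1).

Now $\#(g\mathbb Z^d\cap E)^d$ counts the matrices $X\in\mathbb Z^{d\times d}$ for which every column of $gX$ lies in $E$. Their entries are $O(L)$. The zero matrix contributes $O(1)$ to the integral.

If $X$ has rank $j\ge1$, the integer points of its row space form a primitive lattice $\mathcal L$ of rank $j$ and covolume $O(L^j)$. Fix a basis of $\mathcal L$, written as the rows of a matrix $B$. Then $X=ZB$ with $Z$ as in (B.1). By the Cauchy–Binet formula, some $j\times j$ submatrix $B'$ satisfies $|\det B'|\gtrsim\operatorname{covol}\mathcal L$.

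Keep only the condition that the columns of $gZB'$ lie in $E$. By (B.1), the contribution of $\mathcal L$ is
$$
O\big(|E|^j(\operatorname{covol}\mathcal L)^{-d}\big).
$$
By Schmidt's theorem [S2], $\mathbb Z^d$ has $O(V^d)$ primitive sublattices of rank $j$ and covolume at most $V$. Summing over dyadic $V\lesssim L^j$ and over $j$ completes the proof. $\square$

## Appendix C. Proof of Lemma 3.1

The function $y\mapsto\int_{\rho(y)}^\infty\chi(r/T)e(-tr)\,dr$ is smooth and compactly supported. Apply Poisson summation to it on $g\mathbb Z^d$. The zero frequency cancels the volume term. Put $\xi_k=g^{-\top}k$. By (2.1) and the symmetry $k\mapsto-k$,
$$
\widehat{p_g}(t)=\frac1{|\det g|}\sum_{k\ne0}\Big(\widehat{F_k}(t)+\overline{\widehat{F_k}(-t)}\Big),
\qquad
F_k(r)=\chi(r/T)\,r^d\,b(r\xi_k)\,e(rh(\xi_k)).
$$
Integration by parts gives
$$
|\widehat{F_k}(t)|\lesssim T^{d+1}\big(1+T|t-h(\xi_k)|\big)^{-A}.
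$$
We have $h(\xi_k)\asymp|k|$. Choose $c$ so that $h(\xi_k)\ge4c$ for all $k\ne0$ and $g\in U$. The first assertion follows.

For $t\in[K/2,2K]$, the same bound shows that the conjugate terms have a negligible sum. So do the terms with $|k|\notin[K/C,CK]$, for $C$ large. The multiplier $w(t/K)$ is convolution with $K\check w(K\,\cdot)$. The remaining terms therefore give (3.2), with
$$
a_k(g,R)=\frac{K^{\frac{d+1}2}T^{-\frac m2}}{|\det g|}\int\check w(v)\,e\Big(-\frac{v\,h(\xi_k)}K\Big)\Big[\chi(r/T)\,r^d\,b(r\xi_k)\Big]_{r=R-v/K}\,dv .
$$
By (2.1), the bracket and its $g$-derivatives are $O(T^{m/2}K^{-(d+1)/2})$. Derivatives of the exponential cost powers of $1+|v|$, which $\check w$ absorbs. This gives the bounds on $a_k$.

For (3.3), take $C$ large. On $[T/2,3T]$, the function $p_g(r)$ differs by a polynomial in $r$ from
$$
\sum_{T/C\le|x|\le CT}\mathbf 1_{\{r\ge\rho(gx)\}} .
$$
The kernel $K\check w(K\,\cdot)$ annihilates polynomials. Its tail beyond distance $T/4$ contributes negligibly, since all the functions involved are $O((T+|r|)^d)$. Its convolution with $\mathbf 1_{\{r\ge\rho(gx)\}}$, evaluated at $R$, is the integral in (3.3). $\square$
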